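\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\art}{\textsc{Art}}
\newcommand{\ms}{\textsc{Min}}
\newcommand{\mcg}{\textsc{Mod}}
\newcommand{\cd}{\operatorname{cd}}

\begin{document}

\title{Euclidean Artin groups that are not Helly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that the Artin groups of types $\wt E_6$, $\wt E_7$ and
  $\wt E_8$ are not Helly.  They do not act geometrically on any proper
  injective metric space, even after taking a direct product with a
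  free abelian group.  In types $\wt D_n$ and $\wt E_n$ no such product
  is a Garside group, or even a weak Garside group.  Both results come
  from a general rigidity theorem for abelian subgroups, which also
  shows that mapping class groups of closed surfaces of genus at least
  three are not Helly.
\end{abstract}
\maketitle

Spherical Artin groups are well understood because they are Garside
groups.  A Garside group of finite type has infinite center, so this
cannot be the explanation for euclidean Artin groups.  McCammond and
Sulway \cite{MS} got around the difficulty by making two concessions:
they allowed infinitely many generators, and they passed to a larger
group.  Their work solved the word problem in euclidean type and led to
the proof of the $K(\pi,1)$ conjecture for these groups by Paolini and
Salvetti \cite{PS}.

It has since been hoped that a finite version of the theory applies to
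every Artin group.  The hope takes two forms.  The algebraic form is
that $A\times\Z$ should be a Garside group, at least in the weak sense.
In types $\wt A_n$ and $\wt C_n$ this holds because $A \times \Z$ has
finite index in a braid group \cite{CC}.  Haettel and Huang \cite{HH}
found many further examples, and the general problem is recorded as
open in \cite{CG}.  The geometric form is that Artin groups should be
Helly groups.  Huang and Osajda proved this for weak Garside groups and
for Artin groups of FC type \cite{HO}, and Haettel developed the
connection with the $K(\pi,1)$ conjecture \cite{Ha24}.  Helly groups
are biautomatic, and whether Artin groups and mapping class groups are
Helly is asked in \cite[Section~9]{CCGHO}.

Recent preprints establish the $K(\pi,1)$ conjecture and solve the word
problem for all Artin groups \cite{OA1,OA3}, and exhibit an Artin group
on $116$ generators that is not CAT(0) \cite{OA2}.  None of this
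decides the two questions above, since CAT(0) geometry is modeled on
the $\ell^2$ norm and Helly geometry on the $\ell^\infty$ norm.  Here
we show that both forms of the hope already fail in euclidean type.

There are four main results.  The first is the obstruction behind the
others.  Call a finitely generated free abelian subgroup $\Lambda$ of a
group $\Gamma$ a \emph{flat} if it has finite index in its centralizer.
Call a subgroup $Z$ of corank one in $\Lambda$ a \emph{wall} if
$C_\Gamma(Z)/Z$ is virtually free and not virtually cyclic.

\begin{main}[Flats and walls]\label{main:walls}
  Let $\Gamma$ act geometrically on a proper injective metric space and
  let $\Lambda$ be a flat of rank $N$.
  \begin{enumerate}
  \item Translation length on $\Lambda\otimes\R$ equals $\max_j
    |\chi_j|$ for a basis $\chi_1,\ldots,\chi_N$ of linear forms,
    called the \emph{coordinates} of $\Lambda$.  They are unique up to
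    order and sign.
  \item Every wall $Z$ of $\Lambda$ spans a hyperplane of the form
    $\chi_u=0$ or $\chi_u=\pm\chi_v$.  Call $\{u\}$ or $\{u,v\}$ its
    \emph{support}.  Each $\chi_j$ with $j$ outside the support extends
    to a homomorphism $\psi_j\colon C_\Gamma(Z)\to\R$.
  \item The $\psi_j$ can be chosen so that the following holds for
    every flat $\Lambda'$ having $Z$ as a wall.  With suitable order
    and signs, the coordinates $\chi'_j$ of $\Lambda'$ agree with the
    $\chi_j$ on $Z$, the two supports coincide, and
    $\chi'_j=\psi_j|_{\Lambda'}$ for $j$ outside the support.
  \end{enumerate}
\end{main}

The second gives what are, to our knowledge, the first Artin groups
shown not to be Helly.

\begin{main}[Artin groups that are not Helly]\label{main:helly}
  For $n\in\{6,7,8\}$ and $m\geq 0$, the group $\art(\wt E_n)\times\Z^m$
  does not act geometrically on any proper injective metric space.  In
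  particular it is not Helly.
\end{main}

The third shows that in every simply laced type other than $\wt A_n$,
adding a center is no substitute for the concessions made in \cite{MS}.

\begin{main}[No finite Garside structures]\label{main:garside}
  If $A$ is the Artin group of type $\wt D_n$ with $n\geq 4$, or of
  type $\wt E_6$, $\wt E_7$ or $\wt E_8$, then $A\times\Z^m$ is not a
  weak Garside group for any $m\geq 0$.
\end{main}

The fourth should be compared with the theorem of Haettel, Hoda and
Petyt that mapping class groups act properly and coboundedly on
injective metric spaces \cite{HHP}.  It shows that those spaces cannot
be made proper.

\begin{main}[Mapping class groups]\label{main:mcg}
  The mapping class group of a closed orientable surface of genus at
  least $3$ does not act geometrically on any proper injective metric
  space.  In particular it is not Helly.
\end{main}

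The closest earlier work is that of Hoda \cite{Ho}, who showed that a
crystallographic group is Helly only if its point group preserves a
cube.  Part (1) of Theorem~\ref{main:walls} is his argument, applied to
a minimal set.  His criterion uses finite symmetries of a flat.  The
translations in a euclidean Artin group are not normalized by lifts of
the Weyl group, and parts (2) and (3) recover enough of the missing
symmetry from the walls.  Playing homomorphisms on centralizers against
relations such as the lantern relation is familiar in CAT(0) geometry
\cite{KL,Br}, and there are related obstructions to cubulating Artin
groups \cite{Ha21}.  The shape of the equations in part (2) echoes
Miesch's study of gluings of $\ell^\infty$ half-planes \cite{Mi}.

We do not settle the closing question of \cite{MS}, which asks whether
every Artin group \emph{embeds} in a suitably defined Garside group.
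Our arguments need cocompactness, and they do not apply to embeddings
or to subgroups of finite index.

\medskip\noindent\textbf{Overview:} Part~I collects background on
injective spaces and on commuting elements in euclidean Artin groups.
Part~II studies the geometry near a wall.  Part~III proves the four
main results.

\part{Background}

\section{Injective spaces and Garside groups}

An action is \emph{geometric} if it is properly discontinuous,
cocompact and isometric.  All balls are closed.

\begin{defn}[Injective spaces and Helly groups]
  A metric space is \emph{injective} if every family of balls
  $B(x_i,r_i)$ with $d(x_i,x_j)\leq r_i+r_j$ for all $i,j$ has a common
  point.  Such a space is geodesic, and a nonempty intersection of
  balls in it is again injective.  A connected graph is \emph{Helly} if
  pairwise intersecting balls in its vertex set have a common vertex.
  A \emph{Helly group} is one that acts geometrically on a locally
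  finite Helly graph.  It then acts geometrically on the injective hull
  of the graph, which is a proper injective space containing the vertex
  set isometrically \cite[Section~6]{CCGHO}.
\end{defn}

The only tool we need from the theory of injective hulls is the
following \cite[Propositions~3.1 and~3.7]{La}.

\begin{prop}[Centers]\label{prop:centers}
  Let $X$ be injective and let $\mathcal F$ be the set of functions
  $f\colon X\to\R$ with $f(x)+f(y)\geq d(x,y)$ for all $x,y$.  There is
  a map $\pi\colon\mathcal F\to X$ such that
  \[ d(\pi f,x)\leq f(x),\qquad d(\pi f,\pi f')\leq\sup|f-f'|,\qquad
  \pi(f\circ g^{-1})=g\,\pi f \]
  for all $f,f'\in\mathcal F$, all $x\in X$ and all isometries $g$.
\end{prop}

\begin{defn}[Translation length]
  The \emph{translation length} of an isometry $g$ is
  $\|g\|=\lim_k d(x,g^kx)/k$.  It is independent of $x$, invariant
  under conjugation, and at most $d(x,gx)$.  On an abelian group of
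  isometries it is homogeneous and subadditive.
\end{defn}

\begin{defn}[Weak Garside groups]\label{def:garside}
  A group is \emph{weak Garside} if it acts freely, with finitely many
  orbits, on a lattice $L$, and the action commutes with an
  automorphism $\Delta$ of $L$ such that $x<\Delta x$ and $[x,\Delta x]$
  is finite for all $x$, and for all $x,y$ there is a $k$ with
  $y\leq\Delta^kx$.  This includes Garside groups of finite type, their
  subgroups of finite index, and vertex groups of Garside groupoids of
  finite type.  The formula
  \[ d(x,y)=\min\{k\geq 0\mid \Delta^{-k}x\leq y\leq\Delta^kx\} \]
  is the path metric of a locally finite graph.  Its balls are
  intervals of $L$, so it is a Helly graph; see \cite{HO,Ha24}.
\end{defn}

\section{Twists and frames}\label{sec:frames}

Let $X_n$ be a Dynkin diagram of type $D$ or $E$ with node set $I$,
simple roots $\alpha_i$, simple coroots $\alpha_i^\vee$ and coroot
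lattice $Q^\vee$.  Let $A=\art(\wt X_n)$, let $W$ be its Coxeter group,
and let $s_i$ be the generator of $A$ at the node $i\in I$.  The center
of $A$ is trivial \cite{MS}.  Its Salvetti complex has dimension $n$
and is aspherical \cite{PS}, so $\cd A\leq n$.

\begin{prop}[Translations]\label{prop:bernstein}
  There is a homomorphism $\lambda\mapsto Y^\lambda$ from $Q^\vee$ to
  $A$ lifting the translations of $W$, such that $Y^\lambda$ commutes
  with $s_i$ when $\alpha_i(\lambda)=0$, and
  $Y^\lambda=s_iY^{\lambda-\alpha_i^\vee}s_i$ when $\alpha_i(\lambda)=1$.
\end{prop}

These are the Bernstein--van der Lek relations; see\cite[Section~3.2]{Mac}.  For a neighbor $j$ of $i$ we have
$\alpha_i(-\alpha_j^\vee)=1$.  Hence every homomorphism $\psi$ from a
subgroup containing $s_i$ and all the $Y^\lambda$ to $\R$ satisfies
\begin{equation}\label{eq:bernstein}
  \psi(Y^{\alpha_i^\vee})=\psi(s_i^2).
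\end{equation}

\begin{defn}[Twists]
  For $i\in I$ let $y_i=Y^\lambda$, where $\lambda\in Q^\vee$ is a fixed
  positive multiple of the $i$-th fundamental coweight.  For a nonempty
  connected $K\subset I$ let $\Delta_K$ be the Garside element of
  $\langle s_i\mid i\in K\rangle$ and let $z_K=\Delta_K^2$.  We omit
  braces, so $z_i=s_i^2$.  The elements $y_i$ and $z_K$ are the
  \emph{twists}.  Any two $y_i$ are \emph{compatible}; $y_i$ and $z_K$
  are compatible if $i\notin K$; and $z_K$ and $z_{K'}$ are compatible
  if $K$ and $K'$ are nested, or disjoint and not adjacent.  Compatible
  twists commute.  A \emph{frame} is a maximal set of pairwise
  compatible twists, and the \emph{base frame} is $\{y_i\mid i\in I\}$.
\end{defn}

The combinatorics of frames is that of the graph cubeahedra of
\cite{DHV}.  We record the little that we use.

\begin{lem}[Flips]\label{lem:flips}
  Every frame has $n$ elements, and any one of them can be exchanged
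  for a different twist to give another frame.  Any two frames
  containing $z_i$ are joined by a sequence of such \emph{flips} that
  keep $z_i$.
\end{lem}

\begin{proof}
  Let $J$ be the union of the sets $K$ occurring in a frame.  The frame
  contains $y_i$ exactly when $i\notin J$.  Each $K$ that occurs is
  connected, so it has a node lying in no smaller set of the frame.  It
  has only one: given two such nodes $i$ and $i'$, the component of
  $K\setminus\{i\}$ containing $i'$ could be added.  Call this node the
  root of $K$.  Roots identify the sets of the frame with $J$, so there
  are $n$ twists in all.

  The twist $y_i$ can be exchanged for $z_K$, where $K$ is the component
  of $J\cup\{i\}$ containing $i$.  Let $K$ have root $i$.  If $K$ is
  maximal, then $z_K$ can be exchanged for $y_i$.  Otherwise let $K'$ be
  the next larger set, with root $i'$, and exchange $K$ for the
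  component of $K'\setminus\{i\}$ containing $i'$.  Finally, flipping
  maximal sets other than $\{i\}$ reduces any frame containing $z_i$ to
  $\{z_i\}\cup\{y_j\mid j\neq i\}$.
\end{proof}

\begin{lem}[Independence]\label{lem:indep}
  A frame is a basis of a free abelian group, and this group contains
  no nontrivial power of a twist outside the frame.
\end{lem}

\begin{proof}
  The $y_i$ map to independent translations in $W$, and the $z_K$ lie in
  the kernel of $A\to W$.  The abelianization of this kernel is free on
  the reflections of $W$, and $z_K$ maps to the sum of the reflections
  of the parabolic subgroup $W_K$.  These sums are independent because
  $W_K$ has a reflection lying in no smaller standard parabolic
  subgroup.
\end{proof}

Centralizers in $A$ will be controlled by the following result
\cite[Theorem~8.8]{Bi}.

\begin{thm}[Bieri]\label{thm:bieri}
  Let $G$ be a nonabelian group with $\cd G=N<\infty$.  Then its center
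  has cohomological dimension at most $N-1$.  If the center is free
  abelian of rank $N-1$, then $[G,G]$ is free.
\end{thm}

\part{Flats and walls}

In this part $\Gamma$ acts geometrically on a proper injective space
$X$, and $C(Z)$ denotes the centralizer of $Z$ in $\Gamma$.

\section{Minimal sets}

For a finitely generated free abelian subgroup $Z$ let
\[ \ms(Z)=\{x\in X\mid d(x,zx)=\|z\|\text{ for all }z\in Z\}. \]
The next lemma is a version of the flat torus theorem; compare
\cite{DL}.  We give a proof because we do not assume that $X$ has finite
dimension.

\begin{lem}[Minimal sets]\label{lem:min}
  The set $\ms(Z)$ is nonempty, closed and injective, and $C(Z)$ acts on
  it geometrically.  Translation length extends to a norm on
  $Z\otimes\R$.
\end{lem}

\begin{proof}
  Fix a basis $z_1,\ldots,z_r$ of $Z$ and let $X_R$ be the set of points
  moved at most $R$ by every $z_i$.  Write $x\in X_R$ as $\gamma x_0$
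  with $x_0$ in a fixed compact set.  By properness the tuple
  $(\gamma^{-1}z_i\gamma)_i$ takes only finitely many values, and it
  determines the coset $C(Z)\gamma$.  So $C(Z)$ acts cocompactly on
  $X_R$, and hence on its closed invariant subset $\ms(Z)$ when $R$ is
  large.

  Fix $y\in X$, let $B_k\subset Z$ be the box of side $k$ in the chosen
  basis, and let $f_k\in\mathcal F$ be the average of the functions
  $d(uy,\cdot)$ over $u\in B_k$.  Given $z\neq 1$, cut $B_k$ into maximal
  progressions $u,zu,\ldots,z^{l-1}u$.  There are $o(|B_k|)$ of them.
  By telescoping, each contributes at most $d(y,z^ly)/|B_k|$ to
  $|f_k\circ z^{-1}-f_k|$.  Since $d(y,z^ly)=l\|z\|+o(l)$, the points
  $x_k=\pi f_k$ satisfy $d(x_k,zx_k)\to\|z\|$ for every $z\in Z$.  Move
  them into a compact set using $C(Z)$.  Any limit point lies in
  $\ms(Z)$.

  Now take $c_i\in\ms(Z)$ and radii with $d(c_i,c_j)\leq r_i+r_j$, and
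  put
  \[ f(q)=\inf\{r_i+\|z\|+d(zc_i,q)\mid z\in Z,\ i\}. \]
  Then $f\in\mathcal F$ and $|f\circ z^{-1}-f|\leq\|z\|$.  So $\pi f$
  lies in $\ms(Z)$ and in every ball $B(c_i,r_i)$, which proves
  injectivity.  Finally, by properness only finitely many $z$ have
  $\|z\|$ below any given bound, so the seminorm on $Z\otimes\R$ is a
  norm.
\end{proof}

\begin{lem}[Cubes]\label{lem:cube}
  If $\Lambda$ is a flat of rank $N$, then $V=\Lambda\otimes\R$ is
  linearly isometric to $\R^N$ with the $\ell^\infty$ norm.
\end{lem}

\begin{proof}
  We follow \cite{Ho}.  Let $x\in\ms(\Lambda)$.  The orbit $\Lambda x$ is
  isometric to $\Lambda\subset V$.  There is a $c$ such that every point
  of $\ms(\Lambda)$ is within $c$ of $\Lambda x$ and every point of $V$ is
  within $c$ of $\Lambda$.  Take finitely many pairwise intersecting
  balls $B(v_i,r_i)$ in $V$, and choose $\lambda_i\in\Lambda$ within $c$
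  of $kv_i$.  The balls $B(\lambda_ix,kr_i+c)$ meet in $\ms(\Lambda)$, so
  some $\lambda\in\Lambda$ has $\|\lambda/k-v_i\|\leq r_i+3c/k$ for all
  $i$.  Letting $k\to\infty$ and using compactness of balls, we see that
  $V$ is injective.  Nachbin's theorem \cite{Na} says that a
  finite-dimensional injective normed space has the $\ell^\infty$ norm.
\end{proof}

We write $e_1,\ldots,e_N$ for the basis of $V$ dual to the coordinates,
and we use additive notation in $V$.  The $2N$ forms $\pm\chi_j$ are the
\emph{signed coordinates}.  Conjugation in $\Gamma$ preserves
translation length, so it carries the signed coordinates of a flat to
those of the conjugate flat.

\section{Slices}\label{sec:slices}

Fix a flat $\Lambda$ and a wall $Z$ of $\Lambda$.  Put $C=C(Z)$ and
$M=\ms(Z)$, and fix $x\in\ms(\Lambda)\subset M$.  Let $V_Z\subset V$ be
the span of $Z$, and write it as the kernel of
\[ t=\sum_j a_j\chi_j,\qquad \sum_j|a_j|=1. \]
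The distance from $v\in V$ to $V_Z$ is then $|t(v)|$.  Fix
$g\in\Lambda$ with $t(g)>0$.

\begin{lem}[Bottlenecks]\label{lem:bottle}
  There are $K>0$ and $\gamma\in C$ with the following properties.
  \begin{enumerate}
  \item Given $r$, for all large $n$ every path in $M$ between the
    $r$-neighborhoods of $Zg^{-n}x$ and $Zg^nx$ comes within $K$ of
    $Zx$.
  \item For all large $n$, every path in $M$ from $g^nx$ to
    $\gamma g^nx$ comes within $K$ of $Zx$.
  \end{enumerate}
\end{lem}

\begin{proof}
  The virtually free group $C/Z$ acts geometrically on the proper
  geodesic space $M/Z$, and the image of $g$ has infinite order.  So the
  images of $g^nx$ and $g^{-n}x$ converge to distinct ends of $M/Z$.
  Since $C/Z$ is not virtually cyclic, some $\gamma$ moves the first of
  these ends.  Distinct ends are separated by a ball about the image of
  $x$.
\end{proof}

\begin{defn}[Exposed coordinates]
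  An element $z\in Z$ \emph{exposes} a signed coordinate $\chi$ if
  $\chi(z)>\chi'(z)$ for every other signed coordinate $\chi'$.  The
  condition is open and invariant under positive scaling, so it is
  enough to find such a $z$ in $V_Z$.
\end{defn}

For the rest of the section assume that $z\in Z$ exposes $\chi$.

\begin{defn}[Busemann distance]
  For $y,y'\in M$ put
  \[ \beta(y,y')=\lim_{k\to\infty}\bigl(d(y,z^ky')-k\|z\|\bigr),\qquad
  \delta(y,y')=\beta(y,y')+\beta(y',y). \]
  The sequence is nonincreasing and bounded below by $-d(y,y')$.  The
  function $\beta$ is $C$-invariant, vanishes on the diagonal, satisfies
  the triangle inequality, and has $|\beta|\leq d$.  So $\delta$ is a
  $C$-invariant pseudometric with $\delta\leq 2d$.
\end{defn}

If $\Lambda'$ is a flat containing $Z$, $x'\in\ms(\Lambda')$ and
$h\in\Lambda'$, then
\begin{equation}\label{eq:beta}
  \beta(x',hx')=\lim_k\bigl(\|h+kz\|-k\|z\|\bigr)
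  =\max\{\chi'(h)\mid\chi'(z)=\|z\|\},
\end{equation}
where $\chi'$ ranges over the signed coordinates of $\Lambda'$.  In
particular $\beta(x,hx)=\chi(h)$ and $\delta(x,hx)=0$ for
$h\in\Lambda$.  The same computation gives $\beta(y,uy)=\chi(u)$ and
$\delta(y,uy)=0$ for all $y\in M$ and $u\in Z$.

\begin{defn}[Slices]
  For $y\in M$ and $k\geq 1$, the \emph{slice} through $y$ is
  \[ H_k(y)=M\cap B(z^ky,k\|z\|)\cap B(z^{-k}y,k\|z\|). \]
\end{defn}

\begin{lem}[Slices]\label{lem:slice}
  The slice $H_k(y)$ contains $y$ and is path connected, and each of its
  points $w$ satisfies $\beta(w,y)=\beta(y,w)=0$.  Suppose that finitely
  many balls $B(w_i,r_i)$ of $M$ intersect pairwise and that
  $r_i>\max\{\beta(w_i,y),\beta(y,w_i)\}$ for each $i$.  Then they have a
  common point in $H_k(y)$ for all large $k$.
\end{lem}

\begin{proof}
  A slice is a nonempty intersection of balls in $M$, so it is injective
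  and hence geodesic.  For $w\in H_k(y)$ both $\beta(w,y)$ and
  $\beta(y,w)$ are at most $0$, and their sum is at least $0$.  The
  hypothesis on $r_i$ says that $d(w_i,z^{\pm k}y)\leq r_i+k\|z\|$ for
  large $k$, so the last claim follows from injectivity of $M$.
\end{proof}

The next proposition is the heart of the matter.  The
cocompactness of the action on a proper space is what upgrades a
quasimorphism to a homomorphism.

\begin{prop}[Exposed coordinates extend]\label{prop:extend}
  There is a homomorphism $\psi\colon C\to\R$ that restricts to $\chi$ on
  $\Lambda$.  Its restriction to any flat $\Lambda'\supset Z$ is a signed
  coordinate of $\Lambda'$ exposed by $z$.
\end{prop}

\begin{proof}
  We first show that $\delta(x,y)\leq 2K$ for all $y\in M$.  For each
  integer $n$ choose a power $u_n$ of $z$ with
  $|\chi(g^nu_n)|\leq\|z\|$, and put $x_n=g^nu_nx$.  Both $\beta(x_n,y)$
  and $\beta(y,x_n)$ are less than $r=\|z\|+d(x,y)+1$, which does not
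  depend on $n$.  Choose $n$ large for this $r$ in
  Lemma~\ref{lem:bottle}(1).  For large $k$ the slice $H_k(y)$ meets
  both $B(x_n,r)$ and $B(x_{-n},r)$.  Being path connected, it contains
  a point $w$ within $K$ of $Zx$.  So
  $\delta(x,y)\leq\delta(x,w)+\delta(w,y)\leq 2K$.

  Let $\overline M$ be the metric space obtained from $(M,\delta)$ by
  identifying points at distance zero.  We claim that it is compact.
  Given $y$, we may replace it by some $z^jy$, which has the same image
  in $\overline M$, so that $|\beta(x,y)|\leq\|z\|$.  Then
  $\beta(y,x)\leq 2K+\|z\|$.  By Lemma~\ref{lem:slice} some slice through
  $y$ meets the ball $B(x,2K+\|z\|+1)$ of $M$.  This compact ball
  therefore maps onto $\overline M$, and the map is continuous.

  The group $C$ acts on $\overline M$ by isometries, so it preserves a
  probability measure $\mu$.  For $h\in C$ put
  \[ c(h,y)=\beta(x,hy)-\beta(x,y). \]
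  Both $\beta(x,y')-\beta(x,y)$ and $\beta(x,hy')-\beta(x,hy)$ lie in
  the interval $[-\beta(y',y),\beta(y,y')]$.  Hence
  $|c(h,y)-c(h,y')|\leq\delta(y,y')$, and $c(h,\cdot)$ is a continuous
  function on $\overline M$.  Since $c(hh',y)=c(h,h'y)+c(h',y)$, the
  integral $\psi(h)=\int c(h,y)\,d\mu(y)$ is a homomorphism.  Comparing
  with $y=x$ gives $|\psi(h)-\beta(x,hx)|\leq 2K$.

  For $x'\in\ms(\Lambda')$, the difference between $\psi(h)$ and
  $\beta(x',hx')$ is thus bounded.  On $\Lambda'$ both are positively
  homogeneous, by \eqref{eq:beta}, so they are equal there.  A maximum
  of distinct linear forms is linear only if there is just one of them.
  This proves the last assertion, and $\Lambda'=\Lambda$ gives
  $\psi|_\Lambda=\chi$.
\end{proof}

\begin{prop}[Exposed coordinates are not involved]\label{prop:coeff}
  If $\chi=\pm\chi_j$, then $a_j=0$.
\end{prop}

\begin{proof}
  Let $\gamma$ and $K$ be as in Lemma~\ref{lem:bottle}.  For large $n$ put
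  $p=g^nx$ and $T=t(g^n)$.  Choose $c>d(x,\gamma x)$, independent of $n$,
  so large that $p$ is within $T+c-d(x,\gamma x)$ of $Zx$.  Since
  $\gamma$ moves each point of $Zx$ by $d(x,\gamma x)$, we have
  $d(p,\gamma p)\leq 2T+2c$.  Also
  \[ \beta(p,\gamma p)\leq\beta(p,x)+\beta(x,\gamma x)+\beta(\gamma x,\gamma p)
  =\delta(x,p)+\beta(x,\gamma x)<c, \]
  and likewise $\beta(\gamma p,p)<c$.  By Lemma~\ref{lem:slice} there is
  a point $y$ within $T+c$ of both $p$ and $\gamma p$, with
  $\beta(y,p)=0$.

  Join $p$ to $y$ and $y$ to $\gamma p$ by geodesics in $M$.  By
  Lemma~\ref{lem:bottle}(2), some point $w$ of this path is within $K$ of
  $ux$ for some $u\in Z$.  Both $p$ and $\gamma p$ are at distance at
  least $T-c$ from $Zx$, so $w$ is at distance at least $T-c-K$ from
  both.  Hence $d(w,y)\leq K+2c$ and $d(ux,y)\leq K':=2K+2c$.  The
  element $v=g^nu^{-1}$ now satisfies
  \[ \|v\|=d(ux,p)\leq T+c+K',\qquad |\chi(v)|=|\beta(ux,p)|\leq K'. \]
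  Therefore $T=t(v)\leq(1-|a_j|)(T+c+K')+|a_j|K'$, which gives
  $|a_j|\,T\leq c+K'$.  As $T$ is arbitrarily large, $a_j=0$.
\end{proof}

\part{Main Theorems}

\section{Proof of Theorem A: Flats and walls}

\begin{proof}[Proof of Theorem~\ref{main:walls}]
  Part (1) is Lemma~\ref{lem:cube}.  For (2), keep the notation of
  Section~\ref{sec:slices}.  Suppose that
  $0<|a_j|<\sum_{k\neq j}|a_k|$, and let $\theta<1$ be the ratio of these
  two numbers.  The vector
  $e_j-\theta\sum_{k\neq j}\operatorname{sign}(a_ja_k)e_k$ lies in $V_Z$
  and exposes $\chi_j$, contradicting Proposition~\ref{prop:coeff}.  So
  every nonzero $|a_j|$ is at least $\frac12$.  Hence either one
  coefficient is nonzero, or two are and they have the same absolute
  value.  If $j$ is outside the support, then $e_j\in V_Z$ exposes
  $\chi_j$, and Proposition~\ref{prop:extend} provides $\psi_j$.

  For (3), the restriction of $\psi_j$ to $\Lambda'$ is an exposed signed
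  coordinate, so it lies outside the support for $\Lambda'$ by
  Proposition~\ref{prop:coeff}.  Different $j$ give different
  coordinates, since their restrictions to $Z$ are independent.  By
  symmetry the two supports have the same size, and we have accounted
  for all the coordinates outside them.  If the size is one, the
  remaining coordinate vanishes on $Z$ in both flats.  If it is two, the
  remaining coordinates of $\Lambda$ restrict, up to sign, to a single
  form $\varphi$ on $V_Z$.  Together with the other $\chi_j$ it is a
  basis of forms whose maximum absolute value is the norm of $V_Z$.  So
  $\pm\varphi$ is determined by that norm, and it is the same for
  $\Lambda'$.
\end{proof}

\section{Thin generators and branch nodes}\label{sec:thin}

Let $A$ be as in Section~\ref{sec:frames}.  In this section we assume
that $\Gamma=A\times\Z^m$ acts geometrically on a proper injective
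space.  Put $N=n+m$, so that $\cd\Gamma\leq N$.

\begin{lem}[Frames give flats]\label{lem:frame-flat}
  A frame together with $\Z^m$ generates a flat of rank $N$.  Omitting
  any one twist gives a wall of this flat.
\end{lem}

\begin{proof}
  The subgroup $\Lambda$ in question is free abelian of rank $N$ by
  Lemma~\ref{lem:indep}.  Its centralizer is abelian by
  Theorem~\ref{thm:bieri}, finitely generated by Lemma~\ref{lem:min}, and
  of rank at most $N$.  So $\Lambda$ is a flat.

  Let $Z$ be obtained by omitting a twist, and let $\Lambda'$ come from
  the flipped frame.  The group $C=C(Z)$ is finitely generated and
  contains the subgroups $\Lambda$ and $\Lambda'$, which are not
  commensurable.  A torsion-free virtually polycyclic group has Hirsch
  length equal to its cohomological dimension, so $C$ is not virtually
  polycyclic.  By Theorem~\ref{thm:bieri} the center of $C$ has
  cohomological dimension $N-1$.  It contains $Z$, so it is free abelian
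  of rank $N-1$, and $[C,C]$ is free.  This free group is not cyclic, so
  it meets $Z$ trivially.  Thus $Z$ embeds in the abelianization of $C$,
  and $C$ has a subgroup of finite index of the form $Z\times F$.  Then
  $\cd F\leq 1$, so $F$ is free by Stallings' theorem, and it is not
  cyclic.
\end{proof}

We speak of the coordinates of a frame, meaning those of its flat, and
we write $\R^m$ for the span of the center $\Z^m$.  For a twist $\tau$
in a frame, let $t_\tau$ be the linear form that is $1$ on $\tau$ and
$0$ on $\R^m$ and on the other twists of the frame.  We use three facts
repeatedly.  By Theorem~\ref{main:walls}(2), each $t_\tau$ involves at
most two coordinates.  A vector killed by all the $t_\tau$ lies in
$\R^m$.  By Theorem~\ref{main:walls}(3), a vector in the span of a wall
has the same coordinates in the frames on either side of it.

\begin{defn}[Thin generators]
  The generator $s_i$ is \emph{thin}, with \emph{offset} $c\in\R^m$, if
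  $z_i-c$ has at most one nonzero coordinate in some frame containing
  $z_i$.
\end{defn}

\begin{lem}[Thinness spreads]\label{lem:spread}
  If one generator $s_i$ is thin with offset $c$, then for every $j\in I$
  the vector $z_j-c$ has exactly one nonzero coordinate in every frame
  containing $z_j$.
\end{lem}

\begin{proof}
  By Lemma~\ref{lem:flips} the condition does not depend on the frame.
  If $i$ and $j$ are adjacent, conjugation by $\Delta_{ij}$ fixes $c$ and
  carries $z_i$, in the frame
  $\{z_i,z_{ij}\}\cup\{y_k\mid k\neq i,j\}$, to $z_j$ in the
  corresponding frame.  The diagram is connected.
\end{proof}

In the base frame we identify the span of the $y_i$ with
$Q^\vee\otimes\R$, and we extend the simple roots by zero on $\R^m$.
Then $t_{y_i}$ is a multiple of $\alpha_i$.  Let $E_i$ be its support.

\begin{prop}[Branch nodes]\label{prop:branch}
  Suppose that some generator is thin.  Then some coordinate of the base
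  frame vanishes on $\R^m$, and the diagram is not of type $E$.
\end{prop}

\begin{proof}
  Let $c$ be the offset and put $b_i=\alpha_i^\vee-c$.  We claim that the
  nonzero coordinates of $b_i$ lie in $E_i$.  Flip $y_i$ to $z_i$ across
  the wall $Z$.  In the new frame $t_{z_i}(z_i-c)=1$, so the only nonzero
  coordinate of $z_i-c$ lies in the support, which is again $E_i$.  For
  $j\notin E_i$ it follows that $\psi_j(z_i)=\chi_j(c)$.  The group $C(Z)$
  contains $s_i$ and every $Y^\lambda$, so \eqref{eq:bernstein} gives
  $\chi_j(\alpha_i^\vee)=\psi_j(z_i)=\chi_j(c)$.  This proves the claim.
  Note also that the numbers $\alpha_i(b_j)$ are the entries of the
  Cartan matrix.

  Let $o$ be the branch node.  For each of its three neighbors $i$ we
  have $\alpha_o(b_i)\neq0$, so $b_i$ has a nonzero coordinate in $E_o$.
  Since $|E_o|\leq2$, there are two neighbors $p$ and $q$ and an index $u$
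  with $\chi_u(b_p)\neq0$ and $\chi_u(b_q)\neq0$.  In particular
  $u\in E_p\cap E_q$.  Now $\alpha_p(b_q)=0$, so $E_p$ has a second
  element $v$, and $\chi_v(b_q)\neq0$.  Hence $E_p=E_q=\{u,v\}$, and by
  symmetry $\chi_v(b_p)\neq 0$.  The independent forms $\alpha_p$ and
  $\alpha_q$ therefore have the same span as $\chi_u$ and $\chi_v$.  So
  $\chi_u$ vanishes on $\R^m$.

  In type $E$ only one neighbor of $o$ is a leaf, so we may assume that
  $p$ has a neighbor $r\neq o$.  Since $\alpha_r(b_p)\neq0$, the set $E_r$
  meets $\{u,v\}$.  Since $\alpha_r(b_q)=0$ and $b_q$ has exactly the two
  nonzero coordinates $u$ and $v$, the set $E_r$ contains both.  Then
  $\alpha_p$, $\alpha_q$ and $\alpha_r$ lie in a plane, which is
  impossible.
\end{proof}

It remains to find a thin generator.  For this we use the following
symmetry.

\begin{lem}[Swaps]\label{lem:swap}
  Let $1,2,3$ be consecutive nodes of a path in the diagram, and take a
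  frame containing $z_1$, $z_3$ and $z_{123}$.  Conjugation by
  $\Delta_{123}$ acts on the span of its flat as a reflection $\theta$
  that swaps $z_1$ and $z_3$ and fixes the other twists and $\R^m$.
  Either $\theta$ changes the sign of one coordinate, or it swaps two
  coordinates, possibly with signs.  Accordingly $z_1-z_3$ has one or two
  nonzero coordinates, each of absolute value $\|z_1-z_3\|$.
\end{lem}

\begin{proof}
  The element $\Delta_{123}$ conjugates $s_1$ to $s_3$ and $s_3$ to $s_1$,
  and it commutes with the other twists of the frame.  So $\theta$ is a
  reflection with $(-1)$-eigenvector $z_1-z_3$.  It preserves an
  $\ell^\infty$ norm, so it is a signed permutation of the coordinates.
\end{proof}

\section{Proof of Theorem B: Artin groups that are not Helly}

The diagrams $E_6$, $E_7$ and $E_8$ each contain a path with five nodes.
So Theorem~\ref{main:helly} follows from Proposition~\ref{prop:branch}
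and the next result, in which the assumptions of Section~\ref{sec:thin}
remain in force.

\begin{prop}[Long paths]\label{prop:long}
  If the diagram $X_n$ contains a path $1,2,3,4,5$, then $s_1$ is thin.
\end{prop}

\begin{proof}
  Put $\rho=z_{12345}$.  Let $Z$ be generated by $\Z^m$, by $z_1$, $z_3$,
  $z_5$ and $\rho$, and by the $y_i$ with $i$ off the path.  Adding
  $z_{123}$ gives a frame $\Phi$, and adding $z_{345}$ gives a frame
  $\Phi'$.  Both have $Z$ as a wall.  Lemma~\ref{lem:swap} gives a
  reflection $\theta$ for $\Phi$ that swaps $z_1$ and $z_3$, and a
  reflection $\theta'$ for $\Phi'$ that swaps $z_3$ and $z_5$.  On $V_Z$
  they generate the group $S_3$ of permutations of $z_1,z_3,z_5$.  We work
  in the coordinates of $\Phi$, and $i,j,k$ denote distinct elements of
  $\{1,3,5\}$.

  \emph{Step 1: the differences.}  The vectors $z_1-z_3$, $z_3-z_5$ and
  $z_5-z_1$ are permuted transitively, up to sign, by $\theta$ and
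  $\theta'$.  So they have the same norm $\lambda$ and the same number of
  nonzero coordinates, which is one or two.  These coordinates equal
  $\pm\lambda$.  The three vectors sum to zero, so every coordinate is
  nonzero in exactly two of them or in none.  It follows that each has
  two nonzero coordinates, and that we can number and sign the
  coordinates so that
  \[ z_i-z_j=\lambda(e_i-e_j). \]
  Thus $\theta$ swaps $\chi_1$ and $\chi_3$, and $\theta'$ swaps the
  restrictions of $\chi_3$ and $\chi_5$ to $V_Z$.  The vector
  $y=z_i-\lambda e_i$ does not depend on $i$.

  Let $\tau$ be a twist of $\Phi$ other than $z_1,z_3,z_5$.  The form
  $t_\tau$ takes the same value on $e_1$, $e_3$ and $e_5$.  It involves at
  most two coordinates, so this value is zero, and $t_\tau(y)=0$.  Taking
  $\tau=z_{123}$ shows that $y$ and the $e_i$ lie in $V_Z$, and that
  $1,3,5$ are outside the support of $Z$.  The vector $y$ is fixed by
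  $\theta$ and $\theta'$.  Hence, writing $t_i$ for $t_{z_i}$, the number
  $\kappa=t_i(y)$ does not depend on $i$.  If $\kappa=0$, then $y\in\R^m$
  and $s_1$ is thin.

  \emph{Step 2: the case $\kappa\neq0$ does not occur.}  In this case
  $t_i(e_j)=t_i(e_k)=-\kappa/\lambda\neq0$.  So $t_i$ involves only
  $\chi_j$ and $\chi_k$, and $0=t_i(e_i)=(1-\kappa)/\lambda$.  Thus
  $\kappa=1$ and $\chi_j+\chi_k=-\lambda t_i$.  Summing over $i$ gives
  \[ \chi_1+\chi_3+\chi_5=-\tfrac{\lambda}{2}(t_1+t_3+t_5). \]
  The homomorphism $\Psi=\psi_1+\psi_3+\psi_5\colon C(Z)\to\R$ therefore
  satisfies
  \begin{equation}\label{eq:Psi}
    \Psi(z_i)=-\lambda/2,\qquad \Psi(\rho)=\Psi(z_{123})=0.
  \end{equation}

  Let $h$ be $\Delta_{123}^{\pm1}$, $\Delta_{12345}$, or a product of these.
  Then $h$ normalizes $Z$ and acts on $V_Z$ through $S_3$, so it permutes
  the restrictions of $\chi_1,\chi_3,\chi_5$.  The conjugate of the flat of
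  $\Phi$ by $h$ again has $Z$ as a wall.  By
  Theorem~\ref{main:walls}(3), $\psi_i$ restricts on it to the unique
  signed coordinate that agrees with $\chi_i$ on $Z$.  So
  $\psi_1,\psi_3,\psi_5$ restrict to the conjugates of
  $\chi_1,\chi_3,\chi_5$ in some order, and
  $\Psi(hz_{123}h^{-1})=\Psi(z_{123})=0$.

  View $\langle s_1,\ldots,s_5\rangle$ as the braid group on six strands.
  The elements $z_1$, $z_3$, $z_5$ and $\rho$ are the Dehn twists about the
  boundary curves of a four-holed sphere.  The lantern relation
  \cite[Section~5.1]{FM} expresses $z_1z_3z_5\rho$ as the product of three
  twists about curves in that sphere.  These twists are $z_{123}$, its
  conjugate $z_{345}$ by $\Delta_{12345}$, and the conjugate of $z_{345}$ by
  one of $\Delta_{123}^{\pm1}$.  All three lie in $C(Z)$ and are killed by
  $\Psi$.  But \eqref{eq:Psi} gives $\Psi(z_1z_3z_5\rho)=-3\lambda/2\neq0$,
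  a contradiction.
\end{proof}

\section{Proof of Theorem C: No finite Garside structures}

A Garside element is visible in every coordinate.

\begin{lem}[Garside elements]\label{lem:garside}
  A weak Garside group $\Gamma$ acts geometrically on a proper injective
  space in such a way that some central element $\zeta\neq 1$ satisfies
  $|\chi_j(\zeta)|=\|\zeta\|$ for every coordinate of every flat
  containing $\zeta$.
\end{lem}

\begin{proof}
  Use the injective hull of the Helly graph in
  Definition~\ref{def:garside}, and fix $x\in L$.  There are finitely many
  orbits, so $\Delta^kx=\zeta_0x$ for some $k\geq1$ and
  $\zeta_0\in\Gamma$.  Since $\Delta$ is an isometry commuting with
  $\Gamma$, conjugation by $\zeta_0$ preserves the function
  $g\mapsto d(x,gx)$.  It therefore permutes a finite generating set.  So
  some power $\zeta$ of $\zeta_0$ is central, and it acts on the orbit
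  $\Gamma x$ as $\Delta^K$ for some $K\geq1$.

  The function $g\mapsto\min\{k\in\Z\mid gx\leq\Delta^kx\}$ is subadditive.
  On the span of a flat containing $\zeta$, its homogenization $\sigma$
  satisfies
  \[ \|v\|=\max\{\sigma(v),\sigma(-v)\},\qquad
  \sigma(v+r\zeta)=\sigma(v)+rK. \]
  So $\|\zeta\|=K$, and $\sigma(v)=\|v+r\zeta\|-rK$ for large $r$.  If
  $|\chi_j(\zeta)|<K$, this gives $\sigma(\pm e_j)=0$ and $\|e_j\|=0$, which
  is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:garside}]
  Suppose that $\Gamma=A\times\Z^m$ is weak Garside, and use the action and
  the element $\zeta$ of Lemma~\ref{lem:garside}.  The center of $A$ is
  trivial, so $\zeta\in\Z^m$.  No coordinate of the base frame vanishes on
  $\zeta$.  By Proposition~\ref{prop:branch} it is enough to find a thin
  generator.

  Choose a path $1,2,3$ in the diagram, and consider the frame consisting
  of $z_1$, $z_3$, $z_{123}$ and the $y_i$ with $i$ off the path.  Choose
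  signs so that every $\chi_j(\zeta)$ is positive.  Each $t_\tau$ kills
  $\zeta$, so it is a multiple of a difference of two coordinates.  The
  reflection $\theta$ of Lemma~\ref{lem:swap} fixes $\zeta$, so it swaps two
  basis vectors $e_u$ and $e_v$, and $z_1-z_3=\lambda(e_u-e_v)$ with
  $\lambda\neq0$.

  For $\tau\neq z_1,z_3$ we have $t_\tau(e_u)=t_\tau(e_v)$, so both values are
  zero.  The form $t_{z_1}$ involves $\chi_u$ or $\chi_v$.  It does not
  involve both, since otherwise $t_{z_3}=t_{z_1}\circ\theta=-t_{z_1}$.  After
  renaming we have $t_{z_1}(e_v)=0$.  Then $t_{z_1}(e_u)=1/\lambda$ and
  $t_{z_3}(e_u)=0$.  So every $t_\tau$ kills $z_1-\lambda e_u$, this vector
  lies in $\R^m$, and $s_1$ is thin.
\end{proof}

\section{Proof of Theorem D: Mapping class groups}

Let $S$ be a closed orientable surface of genus $g\geq3$ and put $N=3g-3$.
We use the following standard facts; see \cite{FM}.  The Dehn twists $T_a$
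about the curves of a pants decomposition generate a flat of rank $N$ in
$\mcg(S)$.  Omitting one curve gives a wall, because the resulting quotient
of the centralizer agrees, up to finite groups, with the mapping class group
of a four-holed sphere or a one-holed torus.  Any two pants decompositions
containing a given curve are joined by moves that change one of the other
curves at a time \cite{HT}.

\begin{proof}[Proof of Theorem~\ref{main:mcg}]
  Suppose that $\mcg(S)$ acts geometrically on a proper injective space.
  Twists about nonseparating curves are conjugate.  So they have the same
  translation length $\lambda$, and by Theorem~\ref{main:walls}(3) they
  have the same number $s$ of nonzero coordinates in every pants
  decomposition in which they occur.

  Choose a pants decomposition $P$ whose dual graph is a simple
  $3$-connected cubic graph, and choose $b\in P$.  All curves of $P$ are
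  nonseparating.  The two pairs of pants adjacent to $b$ form a four-holed
  sphere with connected complement and with distinct boundary curves
  $a_1,\ldots,a_4\in P$.  This sphere contains curves $b'$ and $b''$, also
  nonseparating, such that
  \[ T_{a_1}T_{a_2}T_{a_3}T_{a_4}=T_bT_{b'}T_{b''}. \]
  Replacing $b$ by $b'$ or $b''$ gives two more flats with the same wall.
  Number the coordinates of the three flats as in
  Theorem~\ref{main:walls}(3).  For $j$ outside the support of this wall,
  applying $\psi_j$ gives
  \begin{equation}\label{eq:lantern}
    \sum_{i=1}^4\chi_j(T_{a_i})
    =\chi_j(T_b)+\chi'_j(T_{b'})+\chi''_j(T_{b''}).
  \end{equation}

  Suppose that $s=1$.  Then in each of the three flats the twists are
  multiples of distinct basis vectors.  Let $T_{a_1}=\pm\lambda e_j$.  As
  $e_j$ lies in the span of the wall, $j$ is outside the support.  Exactly
  one term of \eqref{eq:lantern} is nonzero, which is impossible.

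  Suppose that $s\geq2$.  For $a\in P$ let $t_a$ be the form dual to $T_a$.
  It involves at most two coordinates.  Every coordinate occurs in at least
  two of these $N$ forms, since if $\chi_j$ occurred only in $t_a$, then $T_a$
  would be a multiple of $e_j$.  By counting, each $t_a$ involves exactly two
  coordinates and each coordinate occurs in exactly two forms.  So the graph
  with the coordinates as vertices and the curves as edges is a union of
  cycles.  The equations $t_{a'}(T_a)=0$ for $a'\neq a$ show that $T_a$ has
  coordinates $\pm\lambda$ on the cycle containing $a$, and zero elsewhere.  In
  particular every cycle has length $s$.

  The same description holds in the other two flats.  The twists about the
  curves of $P\setminus\{b\}$ have the same coordinates in all three, so the
  cycles containing $b$, $b'$ and $b''$ have the same vertex set $B$.  For
  $j\notin B$ the right side of \eqref{eq:lantern} vanishes.  Hence the sum of
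  those $T_{a_i}$ that lie on other cycles is zero.  The twists are
  independent, so there are no such $a_i$.  All four therefore lie on the
  cycle of $b$, which has length at least five.  Choose $j\in B$ that is not
  an endpoint of the edge $b$.  All seven terms of \eqref{eq:lantern} equal
  $\pm\lambda$, so an even multiple of $\lambda$ equals an odd one.  This is a
  contradiction.
\end{proof}

We close with two questions that our methods leave open.  Both the swaps and
the relation \eqref{eq:bernstein} can be lost on passing to a subgroup of
finite index.

\begin{quest}
  Do the Artin groups of type $\wt E_n$, or the mapping class groups, have
  Helly subgroups of finite index?
\end{quest}

Proposition~\ref{prop:branch} needs a branch node in the finite Dynkin
diagram, and in type $D$ it only rules out Garside structures.

\begin{quest}
  Is $\art(\wt D_n)$ Helly?  Is $\art(\wt F_4)\times\Z$ a weak Garside group?
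\end{quest}

\end{document}
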